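\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsthm, amssymb, amsmath}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Qh}{\mathsf{Q}}
\newcommand{\cond}{\mathcal{C}}
\newcommand{\exc}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dr}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\tr}{Tr}

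\title{On super-rough ground states and uniform spanning trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the surface of least Dirichlet energy whose heights lie in independent, uniformly shifted copies of the integers. Up to the shifts, it is the corrector of a convex random functional, yet it has long been predicted to be rougher than any generalized Gaussian free field (GFF). We first represent its law, on every finite graph, in terms of a uniform spanning tree. In a planar box of size $L$, we deduce that the variance at the center is $(16\pi^2)^{-1}\log^2 L+O(\log L)$, and that the surface divided by $\sqrt{\log L}$ converges to a GFF. This proves super-roughness at zero temperature. We then show that the variance is of order $\log L$ in dimension three, as predicted for the Bragg glass, of order $\log\log L$ in dimension four, and bounded in higher dimensions.
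\end{abstract}

\maketitle

\section{Introduction}

Minimizers of random gradient functionals often resemble Gaussian free fields (GFFs) on large scales. The model case is the corrector of stochastic homogenization. For a class of i.i.d.\ conductances in dimension $d\ge3$, it was shown in \cite{MO,MN} to rescale to the solution $\Phi$ of
\begin{equation}
\label{e.ggff}
-\nabla\cdot\bar{\mathbf a}\nabla\Phi=\nabla\cdot W,
\end{equation}
where $\bar{\mathbf a}$ is the homogenized matrix and $W$ is a white noise with some covariance matrix $\Qh$. Gu and Mourrat \cite{GM} called $\Phi$ a \emph{generalized GFF} and $\Qh$ the \emph{effective fluctuation tensor}. They proved that $\Phi$ is Markovian only if $\Qh$ is proportional to $\bar{\mathbf a}$, and that this can fail for the corrector.

Whatever the value of $\Qh$, a generalized GFF is as rough as a classical one. In a box of size $L$, its lattice version has variance of order $\log L$ if $d=2$, and of order $1$ if $d\ge3$. The corresponding upper bounds persist for uniformly convex nonlinear functionals \cite{FN}, and the GFF also governs many gradient Gibbs measures with non-convex potentials \cite{BS,BCS}. It is natural to ask where this picture ends.

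Physicists predict that it ends when disorder acts on discrete heights. Let
\[
\Lambda_L:=\{x\in\Z^d:|x|_\infty<L\},
\]
and let $(\zeta(x))_{x\in\Lambda_L}$ be independent and uniform in $[0,1)$. The \emph{ground state over the random substrate $\zeta$} is the almost surely unique minimizer $h_L$ of
\begin{equation}
\label{e.model}
\sum_{x\sim y}(h(x)-h(y))^2\quad\text{subject to}\quad h(x)\in\zeta(x)+\Z\ \text{ in }\Lambda_L,\quad h=0\ \text{ outside }\Lambda_L.
\end{equation}
This is a standard model of an elastic medium with periodic disorder. For $d=2$ it is expected to be \emph{super-rough}, with variance of order $\log^2L$ \cite{CO,TD}. For $d=3$ the variance is expected to be of order $\log L$, which is the signature of the \emph{Bragg glass} \cite{Nat,Kor,GLD}. We prove both predictions. More precisely, as $L\to\infty$,
\begin{equation}
\label{e.summary}
\E[h_L(0)^2]\ \begin{cases}
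=\dfrac{\log^2L}{16\pi^2}+O(\log L)&\text{if }d=2,\\[2mm]
\asymp\log L&\text{if }d=3,\\
\asymp\log\log L&\text{if }d=4,\\
\asymp1&\text{if }d\ge5.
\end{cases}
\end{equation}

\medskip

The paper has three parts. In Section~\ref{s.tree}, we show that $h_L$ solves, in law, an exact discrete version of \eqref{e.ggff}, where $W$ is a bounded vector field read off a uniform spanning tree. In Section~\ref{s.plane}, we treat $d=2$. The correlations of $W$ then just fail to be summable, and the effective fluctuation tensor at scale $L$ grows like $(4\pi)^{-1}\log L$. After dividing by the square root of this factor, we obtain a classical GFF in the limit. In Section~\ref{s.high}, we treat $d\ge3$ by means of loop-erased walks. Our arguments do not apply at positive temperature, and do not identify the constants for $d\ge3$.

\medskip

Two observations place \eqref{e.model} in the framework of \cite{GM}. First, the generalized GFF is described there as the field whose gradient best approximates a white noise. Take a Gaussian white noise on the edges of the box, let $\Phi$ be the resulting discrete GFF, and let $n$ be the \emph{integer-valued} field whose gradient best approximates the same noise. By Pythagoras' theorem, $n-\Phi$ solves \eqref{e.model} with $\zeta=-\Phi$ modulo $1$. As the amplitude of the noise tends to infinity, these shifts become independent and uniform. Thus $h_L$ is the error made when rounding a GFF of large amplitude.

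\medskip

Second, \eqref{e.model} is a convex problem in disguise. For an edge $e$, let $V_e$ be the piecewise affine interpolation of $t\mapsto(t+\nabla\zeta(e))^2$ between the integers. For real-valued $u$ vanishing outside $\Lambda_L$,
\[
\sum_eV_e(\nabla u(e))=\int_0^1\sum_eV_e\big(\nabla\lfloor u+s\rfloor(e)\big)\,\dd s .
\]
Hence $h_L-\zeta$ minimizes the left side over all such $u$. It is therefore the finite-volume corrector, at slope zero, of a convex integrand that has finite range of dependence and lies within $1/4$ of a quadratic one. By \eqref{e.summary}, the usual corrector bounds fail for this integrand in dimensions two, three and four.

\section{Spanning tree representation}
\label{s.tree}

In this section, we identify the law and the covariance of the ground state on an arbitrary finite graph.

\medskip

Let $G$ be a finite connected graph with vertex set $\Lambda\cup\{\dr\}$ and edge set $\B$. Multiple edges are allowed, but self-loops are not. Each edge $e=(\underline e,\bar e)$ is given an orientation. Functions on $\Lambda$ are extended by $0$ at $\dr$. We set $\nabla v(e)=v(\bar e)-v(\underline e)$, and write $\nabla^*:\R^\B\to\R^\Lambda$ for the adjoint of $\nabla$. Let $-\Delta=\nabla^*\nabla$ and $\G=(-\Delta)^{-1}$. By Kirchhoff's theorem, $\det(-\Delta)$ is the number $\tau$ of spanning trees of $G$. We denote by $\la\cdot,\cdot\ra$ and $\|\cdot\|$ the $\ell^2$ scalar product and norm. The ground state $h$ is the minimizer of $\|\nabla h\|^2$ over $\zeta+\Z^\Lambda$, where $\zeta$ is uniform in $[0,1)^\Lambda$.

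A \emph{cycle} is a simple closed path with distinct edges. An oriented path or cycle is identified with its signed indicator function in $\R^\B$. Fix any $\omega\in\R^\B$ such that $\la\omega,\gamma\ra\ne0$ for every cycle $\gamma$. For a spanning tree $T$ and $e\notin T$, let $\gamma_{T,e}$ be the cycle of $T\cup\{e\}$, oriented as $e$, and let $\sigma_T(e)$ be the sign of $\la\omega,\gamma_{T,e}\ra$. We now take $T$ uniformly at random, take independent variables $(U_e)$ uniform in $(-\frac12,\frac12)$, and set
\begin{equation}
\label{e.W}
W(e):=\begin{cases}U_e&\text{if }e\in T,\\ \frac12\sigma_T(e)&\text{if }e\notin T.\end{cases}
\end{equation}

A \emph{theta graph} with \emph{poles} $a\ne b$ is a union of three self-avoiding paths from $a$ to $b$ that share only their endpoints. We define
\[
\Theta(a,b):=\frac1\tau\,\#\left\{\begin{array}{c}\text{connected spanning subgraphs with $|\Lambda|+2$ edges}\\ \text{that contain a theta graph with poles $a,b$}\end{array}\right\}.
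\]
For disjoint sets of vertices, we put $\Theta(S,S')=\sum_{a\in S,b\in S'}\Theta(a,b)$.

\begin{thm}
\label{t.tree}
The ground state $h$ has the same law as the solution $u$ of $-\Delta u=\nabla^*W$. Moreover, for every $v\in\R^\Lambda$,
\begin{equation}
\label{e.var}
\E\big[\la\nabla h,\nabla v\ra^2\big]=\sum_{e\in\B}\Big(\frac14-\frac{\P[e\in T]}6\Big)\nabla v(e)^2+\frac12\sum_{\{a,b\}}\Theta(a,b)\,(v(a)-v(b))^2,
\end{equation}
where the last sum is over unordered pairs of vertices of $G$, including $\dr$.
\end{thm}

The choice $v=\G(x,\cdot)$ gives $\la\nabla h,\nabla v\ra=h(x)$. The proof also shows that $h$ is uniform in a symmetric convex body. Thus $h(x)$ has an even log-concave density, and its typical size is that of its standard deviation.

\medskip

The geometry behind the first assertion is classical. The Voronoi cell of the lattice of integer cuts of a graph was described in \cite{BHN}. It is a zonotope, and tilings of zonotopes by parallelepipeds go back to \cite{She}. The tilings defined by orienting cycles are studied in \cite{BBY}. For the lattice of integer flows, de Jong and Shokrieh \cite{dJS} used a tiling by spanning trees to compute the mean squared norm over the Voronoi cell. We include the short proof of what we need. We are not aware of an earlier occurrence of \eqref{e.var}, nor of a use of these tilings for the roughness of \eqref{e.model}. A link between periodic disorder and loop-erased walks was found in \cite{WF} for the different, dynamical problem of depinning.

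\subsection{Proof of Theorem~\ref{t.tree}}
We proceed in three steps.

\medskip

\noindent\emph{Step 1.} Let
\[
\mathcal V:=\{u\in\R^\Lambda:\|\nabla u\|\le\|\nabla(u+n)\|\text{ for every }n\in\Z^\Lambda\}.
\]
The translates of this convex set by $\Z^\Lambda$ tile $\R^\Lambda$ up to a null set, and $h$ is the representative of $\zeta$ in $\mathcal V$. Hence $\mathcal V$ has volume $1$, and $h$ is uniform in $\mathcal V$. If $w\in[-\frac12,\frac12]^\B$ and $u=\G\nabla^*w$, then for every $n\in\Z^\Lambda$,
\[
\|\nabla(u+n)\|^2-\|\nabla u\|^2=\sum_e\big(2w(e)\nabla n(e)+\nabla n(e)^2\big)\ge0,
\]
because $\nabla n(e)$ is an integer. Therefore $u\in\mathcal V$.

\medskip

\noindent\emph{Step 2.} For a spanning tree $T$, let $P_T$ be the set of $w$ such that $|w|<\frac12$ on $T$ and $w=\frac12\sigma_T$ outside $T$. The reduced incidence matrix of a tree has determinant $\pm1$, so $\G\nabla^*P_T$ has volume $1/\tau$.

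We claim that these $\tau$ sets are disjoint. Suppose that $w\in P_T$ and $w'\in P_{T'}$ satisfy $\nabla^*w=\nabla^*w'$. Then $w'-w$ is a circulation, so it equals $\sum_{e\notin T}(w'-w)(e)\,\gamma_{T,e}$. Hence
\[
\la\omega,w'-w\ra=\sum_{e\notin T}\Big(w'(e)-\frac12\sigma_T(e)\Big)\la\omega,\gamma_{T,e}\ra\le0,
\]
with equality only if $w'=w$. Exchanging the roles of $w$ and $w'$ gives the opposite inequality. Thus $w=w'$, and so $T=T'$.

By Step 1, the sets $\G\nabla^*P_T$ fill $\mathcal V$ up to a null set. This proves the first assertion.

\medskip

\noindent\emph{Step 3.} It follows that $\la\nabla h,\nabla v\ra$ has the law of $\la W,\nabla v\ra$. When we expand its second moment, the diagonal terms give the first sum in \eqref{e.var}, and the off-diagonal terms involving some $U_e$ vanish. It remains to show that
\begin{equation}
\label{e.offdiag}
\E\sum_{\substack{e,e'\notin T\\ e\ne e'}}\sigma_T(e)\nabla v(e)\,\sigma_T(e')\nabla v(e')=2\sum_{\{a,b\}}\Theta(a,b)(v(a)-v(b))^2.
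\end{equation}
We group the triples $(T,e,e')$ according to the subgraph $H=T\cup\{e,e'\}$. This subgraph contains either exactly two cycles, which are edge-disjoint, or a unique theta graph.

In the first case, $e$ ranges over one cycle and $e'$ over the other. The sum of $\sigma_T(e)\nabla v(e)$ over a cycle is a circulation of $\nabla v$, so $H$ contributes $0$.

In the second case, let $\pi_1,\pi_2,\pi_3$ be the three paths, oriented from the pole $a$ to the pole $b$. The numbers $\omega_i:=\la\omega,\pi_i\ra$ are distinct. We must have $e\in\pi_i$ and $e'\in\pi_j$ with $i\ne j$. If $k$ is the third index, then $\gamma_{T,e}=\pm(\pi_i-\pi_k)$ and $\gamma_{T,e'}=\pm(\pi_j-\pi_k)$. Summing over $e\in\pi_i$ and $e'\in\pi_j$ gives
\[
\operatorname{sgn}(\omega_i-\omega_k)\operatorname{sgn}(\omega_j-\omega_k)\,(v(b)-v(a))^2.
\]
The product of signs is $-1$ if $\omega_k$ is the middle value, and $+1$ otherwise. The six ordered pairs $(i,j)$ thus contribute $2(v(b)-v(a))^2$ in total. This proves \eqref{e.offdiag}. \qed

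\section{Super-roughness and divergence of effective fluctuation tensor}
\label{s.plane}

From now on $\Lambda=\Lambda_L$, and $G$ is obtained from $\Z^d$ by identifying all vertices outside $\Lambda_L$ to $\dr$. We write $\delta(a)=L-|a|_\infty$ for the distance to the boundary. The constants $c,C>0$ do not depend on $L$. In this section, $d=2$.

\begin{thm}
\label{t.plane}
Let $d=2$. As $L\to\infty$,
\begin{equation}
\label{e.point}
\E[h_L(0)^2]=\frac{\log^2L}{16\pi^2}+O(\log L),
\end{equation}
and $4\pi h_L(0)/\log L$ converges in law to a standard Gaussian. Moreover, for every $f\in C_c^\infty((-1,1)^2)$,
\begin{equation}
\label{e.field}
\sqrt{\frac{4\pi}{\log L}}\ \frac1{L^2}\sum_{x\in\Lambda_L}f(x/L)\,h_L(x)\xrightarrow[L\to\infty]{\mathrm{(law)}}\mathcal N\Big(0,\int f\,(-\Delta_D)^{-1}f\Big),
\end{equation}
where $\Delta_D$ is the Dirichlet Laplacian of $(-1,1)^2$.
\end{thm}

By linearity, \eqref{e.field} holds jointly for finitely many test functions. The limit is thus the Dirichlet GFF on the square.

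\medskip

The $\log^2$ law was derived by renormalization group arguments for the glassy phase of Cardy and Ostlund \cite{CO}, see Toner and DiVincenzo \cite{TD}. For ground states, it is supported by the exact optimization experiments of \cite{ZMS,RB}, and its amplitude is discussed in \cite{LDS}. On the rigorous side, Garban and Sep\'ulveda \cite{GS} proved a logarithmic lower bound on the thermal fluctuations of the shifted integer-valued field at high temperature. Super-roughness is discussed as an open problem there and in \cite{DHP,DEHP}. We know of no earlier proof that the variance grows faster than $\log L$.

\subsection{A formal computation}

We will see that $\Theta(a,a+x)\approx\pi^{-2}|x|^{-4}$ away from the boundary. If $v$ is nearly affine up to the scale $\ell$, then \eqref{e.var} suggests
\[
\E\big[\la\nabla h,\nabla v\ra^2\big]\approx\frac14\sum_a\sum_{0<|x|<\ell}\frac{(x\cdot\nabla v(a))^2}{\pi^2|x|^4}\approx\frac{\log\ell}{4\pi}\,\|\nabla v\|^2 .
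\]
This is what \eqref{e.ggff} would give with $\bar{\mathbf a}=\mathbf I$ and $\Qh=(4\pi)^{-1}\log\ell\ \mathbf I$. For $v=\G(0,\cdot)$, the relevant scale at $a$ is $|a|$, and $|\nabla v(a)|\approx(2\pi|a|)^{-1}$. We are led to
\begin{equation}
\label{e.integral}
\int_1^L\frac{\log r}{4\pi}\,\frac{2\pi r\,\dd r}{4\pi^2r^2}=\frac{\log^2L}{16\pi^2}.
\end{equation}
In the physics literature, the mean square increment of $2\pi h$ at distance $r$ is written $\mathcal A\log^2r$. The value of $\Qh$ above corresponds to $\mathcal A=1/2$.

\subsection{Proof of Theorem~\ref{t.plane}}

The plan is to choose $\omega$ so that the signs $\sigma_T$ become determinantal. This gives both $\Theta$ and the characteristic function.

The graph $G$ is embedded in the sphere. Its dual $G^*$ is the grid with vertex set $\{x\in(\Z+\frac12)^2:|x|_\infty<L\}$ and free boundary. Fix a vertex $q$ of $G^*$. Let $\G^*$ be the inverse of the Laplacian matrix of $G^*$ with row and column $q$ removed, extended by $0$ at $q$.

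Orient the boundary of each face of $G$ so that the face lies on its left. The boundaries of the faces other than $q$ form a basis of the space of circulations. We choose $\omega$ to have circulation $1$ along each of them. Then $\la\omega,\gamma\ra>0$ exactly when $q$ lies on the right of the cycle $\gamma$.

The duals of the edges outside $T$ form a uniform spanning tree of $G^*$. We root it at $q$, and write $p(x)$ for the parent of $x$. If $e\notin T$ crosses the dual edge $\{x,p(x)\}$, then $\gamma_{T,e}$ separates $x$ from $q$. Hence $\sigma_T(e)$ orients $e$ so that $x$ is on its left.

For $v\in\R^\Lambda$ and neighbors $x,y$ in $G^*$, let $A_v(x,y)$ be the increment of $v$ along the edge that crosses $\{x,y\}$ with $x$ on its left. Set $A_v(x,y)=0$ for other pairs. The matrix $A_v$ is antisymmetric, and its rows sum to zero. We have shown that
\begin{equation}
\label{e.dual}
\la W,\nabla v\ra=\sum_{e\in T}U_e\nabla v(e)+\frac12\sum_{x\ne q}A_v(x,p(x)).
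\end{equation}

For $a\in\Lambda$, let $x_1,\dots,x_4$ be the dual vertices around $a$ in counterclockwise order, with $x_1=a-(\frac12,\frac12)$. Define the dipoles
\[
\chi_a^1:=\1_{x_3}-\1_{x_1},\qquad\chi_a^2:=\1_{x_4}-\1_{x_2}.
\]
If $v=\1_a$, then $\la g,A_vg'\ra=\sum_i\big(g(x_i)g'(x_{i+1})-g(x_{i+1})g'(x_i)\big)$, with $x_5=x_1$. Factoring this expression and using linearity in $v$, we get
\begin{equation}
\label{e.jac}
\la g,A_vg'\ra=\sum_{a\in\Lambda}v(a)\big(\la g,\chi_a^1\ra\la g',\chi_a^2\ra-\la g,\chi_a^2\ra\la g',\chi_a^1\ra\big).
\end{equation}
Finally, we introduce the antisymmetric matrix $M_v$ and the $2\times2$ matrices $K(a,b)$ given by
\[
M_v:=(\G^*)^{1/2}A_v(\G^*)^{1/2},\qquad K(a,b)_{ij}:=\la\chi_a^i,\G^*\chi_b^j\ra .
\]

\begin{lem}
\label{l.det}
For every $v\in\R^\Lambda$ and $z\in\mathbb C$,
\begin{equation}
\label{e.det}
\E\prod_{x\ne q}\big(1+zA_v(x,p(x))\big)=\det(\mathbf I-zM_v).
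\end{equation}
Moreover,
\begin{equation}
\label{e.HS}
\sum_{\{a,b\}}\Theta(a,b)(v(a)-v(b))^2=-\frac12\tr(M_v^2)=\sum_{a,b\in\Lambda}v(a)v(b)\det K(a,b).
\end{equation}
\end{lem}

\begin{proof}
Give the directed edge $(x,y)$ of $G^*$ the weight $1+zA_v(x,y)$. Since the rows of $A_v$ sum to zero, the weighted Laplacian matrix is the unweighted one minus $zA_v$. So \eqref{e.det} is the directed matrix-tree theorem.

We compare the coefficients of $z^2$ in \eqref{e.det}. By \eqref{e.offdiag} and $\tr M_v=0$, this gives the first equality in \eqref{e.HS}. The second follows by inserting \eqref{e.jac} in $\tr(\G^*A_v\G^*A_v)$.
\end{proof}

\begin{lem}
\label{l.kernel}
For $a\in\Lambda$ and $b=a+x\in\Lambda$ with $x\ne0$,
\begin{equation}
\label{e.Theta.up}
\Theta(a,b)\le C|x|^{-4},\qquad\Theta(a,\dr)\le C\delta(a)^{-2}.
\end{equation}
If $|x|<\delta(a)$, then
\begin{equation}
\label{e.Theta.as}
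\Theta(a,b)=\frac1{\pi^2|x|^4}+O\big(|x|^{-5}+|x|^{-2}\delta(a)^{-2}\big).
\end{equation}
\end{lem}

\begin{proof}
Polarizing \eqref{e.HS} gives
\[
\Theta(a,b)=-\det K(a,b),\qquad\Theta(a,\dr)=\sum_{b\in\Lambda}\det K(a,b).
\]
By Lemma~\ref{l.neumann}, we have $K(a,b)=O(|x|^{-2})$ and
\[
K(a,b)=J^t\,\mathsf H(x)\,J+O\big(|x|^{-3}+\delta(a)^{-2}\big).
\]
Here $\mathsf H$ is the Hessian of $\frac1{2\pi}\log|\cdot|$, and $J$ has columns $(1,1)$ and $(-1,1)$. The eigenvalues of $\mathsf H(x)$ are $\pm(2\pi|x|^2)^{-1}$, and $\det J=2$. This proves \eqref{e.Theta.as} and the first bound in \eqref{e.Theta.up}.

For the second bound, let $g^i=\G^*\chi_a^i$. By \eqref{e.jac}, $\Theta(a,\dr)=\la g^1,A_{\1_\Lambda}g^2\ra$. The matrix $A_{\1_\Lambda}$ is carried by the outer boundary of $G^*$. So this number is twice the signed area of the closed polygon traced by $(g^1,g^2)$ along that boundary. By Lemma~\ref{l.neumann}, the increments of $g^i$ at $y$ are $O((1+|y-a|)^{-2})$. The polygon thus has length $O(\delta(a)^{-1})$, and the bound follows.
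\end{proof}

We apply these results to the two functions
\[
v_0:=\G(0,\cdot),\qquad v_f:=L^{-2}\,\G\big[f(\cdot/L)\big].
\]
Note that $\la\nabla h_L,\nabla v_0\ra=h_L(0)$ and $\la\nabla h_L,\nabla v_f\ra=L^{-2}\sum_xf(x/L)h_L(x)$. The standard estimates on $v_0$ and $v_f$ used below are collected in Lemma~\ref{l.dirichlet}.

\begin{lem}
\label{l.variance}
The estimate \eqref{e.point} holds, and
\[
\E\big[\la\nabla h_L,\nabla v_f\ra^2\big]=\frac{\log L}{4\pi}\,\|\nabla v_f\|^2+O(1).
\]
\end{lem}

\begin{proof}
The right side of \eqref{e.var} equals
\begin{equation}
\label{e.split}
\frac14\sum_{a\ne b\in\Lambda}\Theta(a,b)(v(a)-v(b))^2+O\Big(\|\nabla v\|^2+\sum_{a\in\Lambda}\frac{v(a)^2}{\delta(a)^2}\Big).
\end{equation}
The error term is $O(\log L)$ for $v_0$, and $O(1)$ for $v_f$.

Write $\nabla v(a)\in\R^2$ for the vector of forward differences. Suppose that $1\le\ell\le\delta(a)$, that $|\nabla v(a)|\le m$, and that
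\[
|v(a+x)-v(a)-x\cdot\nabla v(a)|\le m|x|^2/\ell\qquad\text{for }|x|<\ell .
\]
Then \eqref{e.Theta.as} and the symmetries of $\Z^2$ give
\begin{equation}
\label{e.near}
\frac14\sum_{0<|x|<\ell}\Theta(a,a+x)(v(a+x)-v(a))^2=\frac{\log\ell}{4\pi}|\nabla v(a)|^2+O(m^2).
\end{equation}

For $v_f$, we use \eqref{e.near} with $\ell=\delta(a)$ and $m=C/L$. By \eqref{e.Theta.up}, the terms with $|x|\ge\delta(a)$ contribute $O(L^{-2}\log(2L/\delta(a)))$ for each $a$. Replacing $\log\delta(a)$ by $\log L$ costs the same amount. These errors sum to $O(1)$, which proves the second assertion.

For $v_0$, let $\ell(a)=\max(1,|a|/2)$. We have
\[
|v_0(a)-v_0(b)|\le C+\Big|\log\frac{1+|b|}{1+|a|}\Big| .
\]
By \eqref{e.Theta.up}, the terms with $|b-a|\ge\ell(a)$ therefore contribute $O((1+|a|)^{-2})$ for each $a$. If $|a|>L/2$, the remaining terms contribute $O(L^{-2}\log L)$ for each $a$, because $|v_0(a)-v_0(b)|\le C|a-b|/L$ for such pairs. If $|a|\le L/2$, we use \eqref{e.near} with $\ell=\ell(a)$ and $m=C/(1+|a|)$. All errors sum to $O(\log L)$, so
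\[
\E[h_L(0)^2]=\sum_{1\le|a|\le L/2}\frac{\log|a|}{4\pi}|\nabla v_0(a)|^2+O(\log L).
\]
In this range, $|\nabla v_0(a)|^2=(2\pi|a|)^{-2}+O(|a|^{-3}+(L|a|)^{-1})$. The sum is thus within $O(\log L)$ of \eqref{e.integral}.
\end{proof}

\begin{lem}
\label{l.norm}
The operator norms of $M_{v_f}$ and $M_{v_0}$ are bounded uniformly in $L$.
\end{lem}

\begin{proof}
We need to show that $|\la g,A_vg'\ra|\le C\|\nabla g\|\,\|\nabla g'\|$ for all functions $g,g'$ on $G^*$. For $v_f$, which is bounded, this follows from \eqref{e.jac}.

Write $v_0=\sum_{j\ge0}u_j$, where $u_j=\min((v_0-j)_+,1)$, and let $r_j=Le^{-2\pi j}$. By Lemma~\ref{l.dirichlet}, the entries of $A_{u_j}$ are $O(1/r_j)$. They are carried by the annulus $D_j=\{x\in G^*:cr_j\le|x|_\infty\le Cr_j\}$, where we take $c\le\frac12$ and $C\ge1$. Let $\bar g_j$ be the mean of $g$ over $D_j$. Since the rows and columns of $A_{u_j}$ sum to zero,
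\[
\la g,A_{u_j}g'\ra=\sum_{x,y}(g(x)-\bar g_j)\,A_{u_j}(x,y)\,(g'(y)-g'(x)).
\]
By the Poincar\'e inequality in $D_j$, this is at most $C\|\nabla g\|_{\ell^2(D_j)}\|\nabla g'\|_{\ell^2(D_j)}$ in absolute value. The annuli have bounded overlap, so we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.plane}]
Let $v$ be $v_0$, or $v_f$ with $f\ne0$, and let $s^2=\E[\la\nabla h_L,\nabla v\ra^2]$. Recall that $\|\nabla v_f\|^2\to\int f(-\Delta_D)^{-1}f$ and $\|\nabla v_0\|^2=O(\log L)$. By Lemma~\ref{l.variance}, we have $s\to\infty$ and $\|\nabla v\|=o(s)$. It remains to show that $\la W,\nabla v\ra/s$ is asymptotically a standard Gaussian.

The first sum in \eqref{e.dual} has variance at most $\|\nabla v\|^2$, so we may discard it. Fix $t\in\R$ and let $\eps=t/(2s)$. Uniformly in $T$,
\[
\prod_{x\ne q}\big(1+i\eps A_v(x,p(x))\big)=\exp\Big(i\eps\sum_{x\ne q}A_v(x,p(x))+O(\eps^2\|\nabla v\|^2)\Big),
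\]
and the error term tends to $0$. Let $\pm i\lambda_k$ be the non-zero eigenvalues of $M_v$. By \eqref{e.det}, the expectation of the left side is $\prod_k(1-\eps^2\lambda_k^2)$. Lemma~\ref{l.norm} gives $\eps\max_k|\lambda_k|\to0$, while \eqref{e.var} and \eqref{e.HS} give
\[
\sum_k\lambda_k^2=-\frac12\tr(M_v^2)=2s^2+O(\|\nabla v\|^2).
\]
The product therefore converges to $e^{-t^2/2}$.
\end{proof}

\section{Logarithmic roughness in higher dimensions}
\label{s.high}

We now let $d\ge3$.

\begin{thm}
\label{t.high}
There exist $c,C>0$, depending only on $d$, such that for all large $L$,
\[
\begin{array}{rcccll}
c\log L&\le&\E[h_L(0)^2]&\le&C\log L&\text{ if }d=3,\\[1mm]
c\log\log L&\le&\E[h_L(0)^2]&\le&C\log\log L&\text{ if }d=4,\\[1mm]
c&\le&\E[h_L(0)^2]&\le&C&\text{ if }d\ge5.
\end{array}
\]
\end{thm}

Logarithmic growth for $d=3$ was predicted by Nattermann \cite{Nat}, Korshunov \cite{Kor}, and Giamarchi and Le Doussal \cite{GLD}. It was observed numerically for ground states in \cite{MMZ}. The iterated logarithm for $d=4$ was predicted in \cite{CGLD}. To our knowledge, neither rate had been proved.

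The determinantal structure is lost when $d\ge3$. We bound $\Theta$ from above by counting the cycles erased from a random walk, whose frequencies are given by a formula of Qian and Qian \cite{QQ}. We bound it from below by counting the points where two branches of the tree merge, with the help of an argument of Lyons, Peres and Schramm \cite{LPS}.

\subsection{Proof of Theorem~\ref{t.high}}

We write $Q(x,R)=\{y\in\Z^d:|y-x|_\infty\le R\}$ and $Q(R)=Q(0,R)$. Complements are taken in $\Lambda\cup\{\dr\}$. For $R\ge1$, let
\[
\psi(R):=\begin{cases}1&\text{if }d=3,\\ 1/\log(2R)&\text{if }d=4,\\ R^{4-d}&\text{if }d\ge5.\end{cases}
\]
We will show that $\E[h_L(0)^2]$ is comparable to the sum of $\psi(R)$ over dyadic $R\le L$.

We denote by $X$ a simple random walk and by $\LE$ the chronological loop erasure. The capacity in $\Z^d$ is denoted by $\capa$. The effective conductance in $G$ between disjoint sets is
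\[
\cond(S,S')=\sum_{x\in S}\deg(x)\,\P_x[X\text{ hits $S'$ before returning to }S].
\]
We use Wilson's algorithm \cite{Wil} and the following formula, see \cite[Chapter~9]{LL}. Let $D\subset\Lambda$, let $\Delta_{|D}$ be the principal submatrix of $\Delta$ indexed by $D$, and let $\beta$ be a self-avoiding path in $D$ from $x$ to $y$. Then
\begin{equation}
\label{e.LE}
\sum_{n\ge0}\P_x\big[X[0,n]\subset D,\ \LE(X[0,n])=\beta\big]=2d\,F_D(\beta),\quad F_D(\beta):=\frac{\det(-\Delta_{|D\setminus\beta})}{\det(-\Delta_{|D})}.
\end{equation}
Note that $F_D(\beta)$ does not change when $\beta$ is reversed.

\begin{lem}
\label{l.upper}
We have $\sum_{b\ne a}\Theta(a,b)\le C$ for every $a\in\Lambda$. If $R\ge1$ is an integer and $Q(x,4R)\subset\Lambda$, then
\[
\Theta\big(Q(x,R),Q(x,3R)^c\big)\le CR^{2d-4}\psi(R).
\]
\end{lem}

\begin{proof}
A subgraph counted in $\Theta(a,b)$ becomes a spanning tree when two suitable edges at $a$ are removed. This gives the first bound. It also gives the second one when $d\ge5$ or $R<4$. For the other cases, set
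\[
S=Q(x,R),\qquad S_1=Q(x,2R),\qquad S'=Q(x,3R)^c .
\]

\medskip

\noindent\emph{Step 1.} For an unoriented cycle $\gamma$, let $\tau\mu(\gamma)$ be the number of connected spanning subgraphs whose only cycle is $\gamma$. We show that
\begin{equation}
\label{e.step1}
3\,\Theta(S,S')\le\sum_{\gamma\text{ meets $S$ and $S'$}}\mu(\gamma)\,\cond(\gamma\cap S,S').
\end{equation}
Take a subgraph counted in $\Theta(a,b)$, and choose one of its three cycles $\gamma$. Remove the first edge $\{a,z\}$ of the third path from $a$ to $b$. What remains consists of $\gamma$ and of a spanning forest rooted at the vertices of $\gamma$, in which the root of $z$ is $b$. This operation is injective once the removed edge is recorded.

By Wilson's algorithm, the proportion of forests rooted at $\gamma$ in which $z$ has root $b$ is the probability that a walk from $z$ first hits $\gamma$ at $b$. We sum over the edges $\{a,z\}$, over $a\in\gamma\cap S$ and over $b\in\gamma\cap S'$. The result is at most $\cond(\gamma\cap S,S')$, which gives \eqref{e.step1}.

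\medskip

\noindent\emph{Step 2.} Let $\exc$ be $\deg(\dr)$ times the law of the walk on $G$ started at $\dr$ and stopped at its first return to $\dr$. We erase the loops of this excursion as they appear, including the last one, which passes through $\dr$. We claim that the $\exc$-integral of the number of times that $\gamma$ is erased equals $2\mu(\gamma)$.

Fix an orientation of $\gamma$. Fix also a self-avoiding path $\eta$ from $\dr$ to $\gamma$ that meets $\gamma$ only at its endpoint; it is trivial if $\dr\in\gamma$. The cycle is erased with $\eta$ left over exactly when the current loop erasure is $\eta$ followed by all but the last edge of $\gamma$, and the next step is along that edge. By \eqref{e.LE}, the integral of the number of such times is
\[
\tau^{-1}\det\big(-\Delta_{|\Lambda\setminus(\eta\cup\gamma)}\big).
\]
The determinant counts the spanning forests rooted at $\eta\cup\gamma$. Summing over $\eta$ and the two orientations proves the claim.

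Let $N$ be the number of erased cycles that meet both $S$ and $S'$, and let $\mathcal R$ be the range of the excursion. By \eqref{e.step1} and the monotonicity of $\cond$,
\begin{equation}
\label{e.step2}
6\,\Theta(S,S')\le\int N\ \cond(\mathcal R\cap S,S')\,\dd\exc .
\end{equation}

\medskip

\noindent\emph{Step 3.} For disjoint sets $E,E'$, a \emph{passage} from $E$ to $E'$ is a visit to $E$ such that the next visit to $E\cup E'$ is in $E'$. Let $N(E,E')$ be the number of passages. Erasing a loop from a path never increases $N(E,E')$. It decreases it by at least one if the loop is based in $E$ and visits $E'$. A cycle counted in $N$ is based either in $S_1$ or in $S_1^c$, so
\begin{equation}
\label{e.passages}
N\le N(S_1,S')+N(S_1^c,S).
\end{equation}
The $\exc$-integral of the number of steps taken from a vertex $y$ is $\deg(y)$. By the Markov property, $\int N(E,E')\,\dd\exc\le\cond(E,E')$. Therefore
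\[
6\,\Theta(S,S')\le\big(\cond(S_1,S')+\cond(S_1^c,S)\big)\,\cond(S,S')\le CR^{2d-4}.
\]
This is the result for $d=3$.

\medskip

\noindent\emph{Step 4.} Let $d=4$. From any point outside $Q(x,3R)$, a walk on $\Z^4$ avoids $S$ forever with probability at least $c$. Hence $\cond(\mathcal R\cap S,S')\le C\capa(\mathcal R\cap S)$.

We cut the excursion into pieces. A piece starts at the first visit to $Q(x,3R)$ at or after the end of the previous piece. It ends when the walk has moved by $\lceil R/3\rceil$ in the norm $|\cdot|_\infty$. Let $I$ be the number of pieces and $\mathcal R_1,\dots,\mathcal R_I$ their ranges. The passages in \eqref{e.passages} start in $Q(x,3R)$ and move by more than $R$. So two passages of the same kind cannot start in the same piece, and $N\le2I$. By subadditivity of the capacity,
\[
\Theta(S,S')\le C\int I\sum_{i\le I}\capa(\mathcal R_i)\,\dd\exc .
\]

We have $\exc[I\ge1]=\cond(Q(x,3R),\{\dr\})\le CR^2$. At the end of each piece, the number of remaining pieces has an exponential tail, uniformly in the past and in $R$, by transience.

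We now use the estimate $\E[\capa(X[0,n])]\le Cn/\log n$ in $\Z^4$, see \cite{Law,ASS}. The duration of a piece divided by $R^2$ has an exponential tail, and the capacity is subadditive. Thus the conditional expectation of $\capa(\mathcal R_i)$ at the start of the piece is at most $CR^2\psi(R)$. The strong Markov property yields
\[
\Theta(S,S')\le C\sum_{i\ge1}(i+C)\,\exc[I\ge i]\,R^2\psi(R)\le CR^4\psi(R).\qedhere
\]
\end{proof}

For the lower bound, we fix a large integer $\kappa=\kappa(d)\ge10$. By Lemma~\ref{l.dirichlet}, we can choose it so that $v_0=\G(0,\cdot)$ satisfies
\begin{equation}
\label{e.gap}
v_0(a)-v_0(b)\ge cR^{2-d}\qquad\text{for }a\in Q(2R),\ b\notin Q(\kappa R),\ 4\kappa R\le L.
\end{equation}

\begin{lem}
\label{l.lower}
Let $d\in\{3,4\}$. If $R$ is a large even integer and $4\kappa R\le L$, then
\[
\Theta\big(Q(2R),Q(\kappa R)^c\big)\ge cR^{2d-4}\psi(R).
\]
\end{lem}

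\begin{proof}
Let $B=Q(\kappa R)$. Its equilibrium measure is
\[
e_B(x)=2d\,\P_x[X\text{ hits $\dr$ before returning to }B]\qquad(x\in B).
\]
The \emph{branch} of a vertex is its path to $\dr$ in $T$. Let $m(x,x')$ be the vertex where the branches of $x$ and $x'$ merge. We claim that for $a\in Q(2R)$,
\begin{equation}
\label{e.tripod}
\sum_{x,x'}e_B(x)\,e_B(x')\,\P[m(x,x')=a]\le6\,\Theta(\{a\},B^c).
\end{equation}
The idea is to reverse the two paths that lead to $a$.

Condition on the branch $\eta$ of $a$, and let $D=\Lambda\setminus\eta$. We run Wilson's algorithm from $x$ and then from $x'$. We have $m(x,x')=a$ exactly when two things happen. First, the path from $x$ consists of some $\beta\subset D$ ending at a neighbor $y$ of $a$, followed by $a$. Second, the walk from $x'$ first hits $\eta\cup\beta$ at $a$, coming from a neighbor $z$. For given $\beta$ and $z$, this has probability
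\[
F_D(\beta)\,(-\Delta_{|D\setminus\beta})^{-1}(x',z).
\]

Let $X$ and $X'$ be independent walks from $y$ and $z$, killed at $\dr$. Let $s$ and $s'$ be the times of their last visits to $B$. By \eqref{e.LE}, $e_B(x)F_D(\beta)$ is the probability that $X[0,s]\subset D$ and that $\LE(X[0,s])$ is the reversal of $\beta$. Similarly,
\[
\sum_{x'}e_B(x')\,(-\Delta_{|D\setminus\beta})^{-1}(x',z)=\P\big[X'[0,s']\subset D\setminus\beta\big].
\]
The left side of \eqref{e.tripod} thus equals $\sum_{y,z\sim a}\P[E_{y,z}]$, where
\[
E_{y,z}:=\big\{X[0,s]\cap\eta=\varnothing,\ \ X'[0,s']\cap\big(\eta\cup\LE(X[0,s])\big)=\varnothing\big\}.
\]

Now use $\eta$, $X$ and $X'$, in this order, to start Wilson's algorithm. On $E_{y,z}$, the walk $X$ hits $\eta$ outside $B$. The part of its loop erasure that lies in $B$ is contained in $\LE(X[0,s])$. So $X'$ also hits the current tree outside $B$. Hence the vertex $b$ common to the three tree paths between $a$, $y$ and $z$ is outside $B$.

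Adding the edges $\{a,y\}$ and $\{a,z\}$ to $T$ then creates a theta graph with poles $a$ and $b$. Each subgraph arises in this way from at most six triples $(T,y,z)$. This proves \eqref{e.tripod}.

To conclude, let $\Sigma$ and $\Sigma'$ be the sets of points of the faces $\{x_1=-\kappa R\}$ and $\{x_2=\kappa R\}$ of $B$ whose other coordinates lie in $[-R/2,R/2]$. The gambler's ruin estimate and transience give $e_B\ge c/R$ on these sets. So each of them has $e_B$-mass at least $cR^{d-2}$. By Lemma~\ref{l.merge},
\[
\P[m(x,x')\in Q(2R)]\ge c\,\psi(R)\qquad\text{for }x\in\Sigma,\ x'\in\Sigma'.
\]
Summing \eqref{e.tripod} over $a\in Q(2R)$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.high}]
We use \eqref{e.var} with $v=v_0$. The first sum there is comparable to $\|\nabla v_0\|^2=v_0(0)$, which is of order $1$. This gives the lower bound for $d\ge5$. Let $\mathcal E$ denote the second sum. Below, $R$ and $r$ range over powers of $2$.

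\medskip

\noindent\emph{Lower bound.} Let $d\in\{3,4\}$. A geometric sum is comparable to its largest term, so \eqref{e.gap} implies
\[
(v_0(a)-v_0(b))^2\ge c\sum_{R\le L/(4\kappa)}R^{4-2d}\,\1_{\{a\in Q(2R),\ b\notin Q(\kappa R)\}}.
\]
By Lemma~\ref{l.lower}, $\mathcal E\ge c\sum_{C\le R\le L/(4\kappa)}\psi(R)$.

\medskip

\noindent\emph{Upper bound.} Let $\rho(a)=\min(1+|a|_\infty,\delta(a))$. Let $\pi(a,r)$ be the sum of $\Theta(a,b)$ over $b=\dr$ and over all $b\in\Lambda$ with $|b-a|_\infty\ge r$. By Lemma~\ref{l.dirichlet}, we have $v_0(a)\le C\rho(a)(1+|a|)^{1-d}$, and
\[
|v_0(b)-v_0(a)|\le C|b-a|\,(1+|a|)^{1-d}\qquad\text{if }|b-a|_\infty\le\rho(a)/2 .
\]
For a pair to which the last bound applies in neither order, we use $(v_0(a)-v_0(b))^2\le v_0(a)^2+v_0(b)^2$. We obtain
\[
\mathcal E\le C\sum_{r\le L}r^2\sum_{a:\,\rho(a)\ge r}(1+|a|)^{2-2d}\,\pi(a,r/2).
\]

For $r\ge100$, cover $\{\rho\ge r\}$ with bounded overlap by cubes $Q(x,\lfloor r/10\rfloor)$ centered in this set. On each cube, $1+|a|$ varies by a bounded factor. By Lemma~\ref{l.upper}, the average of $\pi(a,r/2)$ over the cube is at most $Cr^{d-4}\psi(r)$. For $r<100$, we use the first bound of that lemma. Since $\sum_{|a|\ge cr}(1+|a|)^{2-2d}\le Cr^{2-d}$, we get
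\[
\mathcal E\le C\sum_{r\le L}\psi(r).
\]
This dyadic sum is of order $\log L$ if $d=3$, of order $\log\log L$ if $d=4$, and bounded if $d\ge5$.
\end{proof}

\appendix

\section{Green functions in a box}

We record standard consequences of the expansion of the Green function $\mathsf g$ of $-\Delta$ on $\Z^d$, see \cite[Chapters~4 and~6]{LL} and \cite{FU}. For $d=2$, $\mathsf g$ is minus the suitably normalized potential kernel. Its second differences then agree with the corresponding derivatives of $-\frac1{2\pi}\log|x|$ up to $O(|x|^{-3})$.

\begin{lem}
\label{l.dirichlet}
Let $d\ge2$. On every edge adjacent to $a\in\Lambda_L$, we have $|\nabla v_0|\le C(1+|a|)^{1-d}$.

\noindent(1) If $d\ge3$, then $v_0(a)\le C(1+|a|)^{2-d}$. The reverse bound holds with a constant $c>0$ when $|a|_\infty\le L/2$.

\noindent(2) If $d=2$, then $v_0(a)=\frac1{2\pi}\log\frac L{1+|a|}+O(1)$. For $1\le|a|\le4L/5$, the second differences of $v_0$ at $a$ are $O(|a|^{-2})$, and
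\[
\nabla v_0(a)=-\frac a{2\pi|a|^2}+O(|a|^{-2}+L^{-1}).
\]

\noindent(3) If $d=2$, the differences of $v_f$ of order $k\le2$ are $O(L^{-k})$, and $\|\nabla v_f\|^2\to\int f(-\Delta_D)^{-1}f$.
\end{lem}

\begin{proof}
The function $v_0-\mathsf g$ is harmonic in $\Lambda_L$, with oscillation $O(L^{2-d})$. Interior estimates for harmonic functions give the stated upper bounds and asymptotics away from the boundary. Near the boundary, we apply the same estimates to the odd reflection of $v_0$. The lower bound in (1) follows from the Harnack inequality. For (3), extend $v_f$ and $f$ by odd reflection to the torus of side $4L$. The Fourier coefficients of $f(\cdot/L)$ decay faster than any power, uniformly in $L$, and the claims follow.
\end{proof}

\begin{lem}
\label{l.neumann}
Let $d=2$. Let $\chi$ and $\chi'$ be differences of two unit masses of $G^*$, located within distance $2$ of points $a,b\in\Lambda_L$ respectively. Then
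\[
\la\chi,\G^*\chi'\ra=O\big((1+|a-b|)^{-2}\big),\qquad\la\chi,\G^*\chi'\ra=\la\chi,\mathsf g*\chi'\ra+O(\delta(a)^{-2}).
\]
\end{lem}

\begin{proof}
Let $\mathsf g_L$ be the Green function of the torus of side $4L$. For $|z|_\infty\le2L$, its second differences at $z$ are those of $\mathsf g$, up to $O(L^{-2})$. To see this, write both as time integrals of heat kernels. Use Gaussian bounds on the periodic images for times below $L^2$, and Fourier analysis for later times.

By the method of images, $\la\chi,\G^*\chi'\ra$ is the sum of $\la\chi,\mathsf g_L*\chi''\ra$ over the four images $\chi''$ of $\chi'$ under the reflections $x_i\mapsto2L-x_i$. The three non-trivial images of $b$ are at distance at least $\max(\delta(a),|a-b|_\infty)$ from $a$ on the torus. Both estimates follow.
\end{proof}

\section{Two branches merge in a prescribed cube}

We prove here the estimate used in Lemma~\ref{l.lower}, whose notation we keep. The argument is a localized form of that of \cite{LPS}.

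\begin{lem}
\label{l.merge}
Under the assumptions of Lemma~\ref{l.lower}, we have $\P[m(x,x')\in Q(2R)]\ge c\,\psi(R)$ for every $x\in\Sigma$ and $x'\in\Sigma'$.
\end{lem}

\begin{proof}
Let $X$ and $Y$ be independent walks from $x$ and $x'$, killed at $\dr$. By Wilson's algorithm, $m(x,x')$ has the law of the first point of $\LE(X)$ visited by $Y$. Define three regions:
\begin{align*}
D_1&:=\{y:-(\kappa+1)R\le y_1\le R,\ |y_j|\le R\text{ for }j\ne1\},\\
D_2&:=\{y:y_1\ge-R,\ |y_j|\le R\text{ for }j\ne1\}\cup Q(2\kappa R)^c,\\
D_3&:=\{y:0\le y_2\le(\kappa+1)R,\ |y_j|\le R\text{ for }j\ne2\}\cup Q(2R).
\end{align*}
They satisfy $D_1\cap D_2=Q(R)$ and $D_3\cap(D_1\cup D_2)\subset Q(2R)$.

By the Harnack inequality, the Green function of $D_1$ from $x$ is at least $cR^{2-d}$ on $Q(R/2)$. Likewise, that of $D_3$ from $x'$ is at least $cR^{2-d}$ on $Q(R)$. By transience, a walk from $Q(R/2)$ stays in $D_2$ until it is killed with probability at least $c$.

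For times $k,n$, let $\beta=\LE(X[0,k])$. When $X_k=Y_n$, let $i$ and $j$ be the smallest indices of the vertices of $\beta$ visited by $Y[n,\infty)$ and by $X[k,\infty)$ respectively. Let $\Upsilon$ be the number of pairs $(k,n)$ such that
\[
X[0,k]\subset D_1,\qquad X_k=Y_n\in Q(R/2),\qquad X[k,\infty)\cup Y[n,\infty)\subset D_2,\qquad i\le j .
\]
For such a pair, $\beta_0,\dots,\beta_j$ are never erased. So $\beta_i$ belongs to $\LE(X)$, to the range of $Y$, and to $D_1\cap D_2$. Writing $Z=\LE(X)\cap Q(R)$, we see that
\begin{equation}
\label{e.implies}
\Upsilon>0\quad\Longrightarrow\quad X\subset D_1\cup D_2\ \text{ and }\ Y\text{ hits }Z.
\end{equation}

Given the two pasts with $X_k=Y_n$, the two futures are i.i.d. By symmetry, the condition $i\le j$ costs at most a factor $2$. Therefore $\E[\Upsilon]\ge cR^{4-d}$. On the other hand, $\Upsilon$ is at most the number of intersections of $X$ and $Y$ in $Q(R/2)$. Hence
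\[
\E[\Upsilon^2]\le CR^{4-2d}\sum_{z,z'\in Q(R/2)}(1+|z-z'|)^{4-2d}\le C\,\frac{R^{8-2d}}{\psi(R)} .
\]
By the Cauchy--Schwarz inequality, $\P[\Upsilon>0]\ge c\,\psi(R)$.

For a fixed set $Z\subset Q(R)$, the last-exit decomposition gives
\[
\P[Y\text{ hits }Z]\le CR^{2-d}\capa(Z)\le C\,\P[Y\text{ hits $Z$ before leaving }D_3].
\]
We apply this conditionally on $X$, and use \eqref{e.implies}. With probability at least $c\,\psi(R)$, the walk $X$ stays in $D_1\cup D_2$ and $Y$ hits $\LE(X)$ before leaving $D_3$. On this event, the first point hit lies in $Q(2R)$.
\end{proof}

\end{document}
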